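\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,tikz}
\def\cro{{\mbox {\sc cr}}}
\newtheorem{observation}{Observation}

\begin{document}

\title{New Upper and Lower Bounds on the Crossing Number of Crossing-Critical Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{New Bounds for Crossing-Critical Graphs}
\institute{}
\maketitle

\begin{abstract}
A graph is $k$-crossing-critical if it needs at least $k$ crossings in the plane, while fewer than $k$ suffice after the deletion of any edge. Richter and Thomassen conjectured in 1993 that such a graph has crossing number at most $k+O(\sqrt{k})$. The best upper bound so far was $3k/2+O(1)$. We improve it to $4k/3+o(k)$, and to $k+o(k)$ if all degrees are odd. We also disprove the conjecture: for every large $k$, some $k$-crossing-critical graph has crossing number at least $(1+10^{-8})k$.
\end{abstract}

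\section{Introduction}

Let $\cro(G)$ denote the {\em crossing number} of $G$, the least number of crossings with which $G$ can be drawn in the plane. Graphs may have parallel edges, but no loops. We call $G$ {\em $k$-crossing-critical} if $\cro(G)\ge k$ and every edge $e$ satisfies $\cro(G-e)<k$.

Deleting a single edge can save many crossings, so the crossing number of such a graph may exceed $k$. Complete bipartite graphs show that the excess can have order $\sqrt{k}$. Richter and Thomassen \cite{RT93} conjectured that this is the worst case, that is, $\cro(G)\le k+O(\sqrt{k})$. Equivalently, some edge of every graph could be deleted at a loss of only $O(\sqrt{\cro(G)})$ crossings. This is true for dense graphs \cite{FT08}.

For general $k$-crossing-critical graphs, Richter and Thomassen proved the bound $2.5k+16$. Bar\'at and T\'oth \cite{BT22} lowered it to $2k+O(\sqrt{k})$. Balogh, Lea\~nos and Salazar \cite{BLS15} reached the coefficient $3/2$ for $2$-connected graphs that are large in terms of $k$ and in which every vertex has at least three neighbors. Very recently, Choi, Gauci, Hlin\v{e}n\'y, Masa\v{r}\'{\i}k and Wesolek \cite{C26} obtained $3k/2+O(1)$ with no further assumption.

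We reduce the coefficient again, and we show that it cannot be reduced to $1$.

\begin{theorem}\label{upper}
For every $\varepsilon>0$ there is a constant $c(\varepsilon)$ such that every $k$-crossing-critical multigraph $G$ satisfies the following.\\
{\rm (i)} $\cro(G)\le (4/3+\varepsilon)k+c(\varepsilon)$.\\
{\rm (ii)} If all degrees of $G$ are odd, then $\cro(G)\le (1+\varepsilon)k+c(\varepsilon)$.
\end{theorem}

\begin{theorem}\label{lower}
For every sufficiently large $k$, there is a simple $k$-crossing-critical graph $G$ with $\cro(G)\ge (1+10^{-8})k$.
\end{theorem}

Thus the conjecture of Richter and Thomassen is false, even in the weaker form $k+o(k)$, although this weaker form holds for cubic graphs. We do not determine the best coefficient, which lies between $1+10^{-8}$ and $4/3$. The proof of Theorem~\ref{upper} uses compactness and gives no value for $c(\varepsilon)$. The proof of Theorem~\ref{lower} is an explicit construction, and it can be read independently. The main notations are collected at the end.

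\section{The Proof of Choi et al.}

The proof in \cite{C26} first shows that a counterexample has a linear number of edges and crossings. A small separator then breaks it into bounded parts. In one of them, roughly speaking, there is an edge whose endvertices are joined by two further short edge-disjoint paths. Inserting this edge along the less crossed path gives the coefficient $3/2$. We use the same preparatory tools, which are the following.

\begin{itemize}
\item[(A)] \cite{PT00} For every edge $e$ of $G$, we have $\cro(G)\le \cro(G-e)+|E(G)|$.
\item[(B)] (Crossing Lemma \cite{ACNS82,L83}) A simple graph with $N$ vertices and $m\ge 4N$ edges has crossing number $\Omega(m^3/N^2)$.
\item[(C)] For all $c,\delta>0$ there is an $r$ such that every graph with $N$ vertices and crossing number at most $cN$ has a set of at most $\delta N$ vertices whose deletion leaves components with at most $r$ vertices.
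\end{itemize}

For planar graphs, (C) is due to Lipton and Tarjan \cite{LT80}. In general, turn the crossings into vertices, apply the planar case, and replace each selected crossing by the endvertices of its two edges. We also need two reductions.

\medskip

\noindent{\bf Lemma 0.} \cite{C26}
{\em Let $G$ be $k$-crossing-critical.\\
{\rm (i)} There is a $k$-crossing-critical graph with the same crossing number in which every vertex has at least three distinct neighbors.\\
{\rm (ii)} If $G$ has $p\ge2$ parallel edges, then $\cro(G)\le pk/(p-1)$.}

\medskip

\noindent{\bf Proof of Lemma 0.}
(i) Delete the isolated vertices. By criticality, no vertex has exactly one neighbor. A vertex joined only to $x$ and $y$, by $p$ and $p'\ge p$ edges, can be replaced by $p$ parallel $xy$ edges without changing the crossing number. This also holds after the deletion of an edge, so criticality is preserved. Repeat while possible. (ii) Delete one of the $p$ edges, take an optimal drawing, and put the edge back along the least crossed of the others. $\Box$

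\section{Proof of Theorem~\ref{upper}}

We pass to a limit of counterexamples and look at the neighborhood of a typical vertex. Apart from easy cases, it is an infinite graph with one or two ends. We show that a deleted edge can be put back at negligible cost, after moving some vertices, unless it lies in a minimum cut between two ends. If this cut has $w$ edges, we lose a factor of at most $w/(w-1)$.

So the only obstacle to the coefficient $4/3$ is a long chain of minimum cuts with at most three edges. Such a chain is planar, and we can shorten it in advance. We begin with this step. For fixed $k$, a related shortening of long, narrow subgraphs was used by Dvo\v{r}\'ak, Hlin\v{e}n\'y and Mohar \cite{DHM18}.

\medskip

A {\em band} is a sequence $v_1,\ldots,v_t$ of distinct vertices, with a partition of the edges incident with them into at most three trails, called {\em strands}. Each strand must have the form $xv_{i_1}\ldots v_{i_p}y$, where $i_1<\cdots<i_p$ and $x,y$ are not in the sequence. Every interval of a band is a band.

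\begin{observation}\label{band}
Suppose that every vertex has at least three distinct neighbors, and consider a band with $t\ge3$ vertices.\\
{\rm (i)} Consecutive vertices are adjacent. There are three strands, and each visits at least one of any three consecutive vertices.\\
{\rm (ii)} The band can be drawn in a disc without crossings, so that its six outer edges run to the boundary.
\end{observation}

Indeed, each vertex is on at least two strands, so consecutive vertices share a strand. If only two strands visited three consecutive vertices, then the middle one would have only two neighbors. For (ii), draw the strands from left to right. The strands through $v_i$ may leave it in any vertical order, and we can choose this order so that the strands through $v_{i+1}$ are next to each other.

Let $L\ge100$ be an integer. A band is {\em long} if $t\ge 2L+6$. To {\em shorten} it, contract each of the sets $\{v_{L+1},v_{L+2},v_{L+3}\}$ and $\{v_{L+4},\ldots,v_{t-L}\}$ to a vertex, and delete the loops. This leaves $2L+2$ vertices. The two new vertices have degree $6$, and they are joined by three parallel edges.

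\begin{lemma}\label{short}
Suppose that every vertex of $G$ has at least three distinct neighbors, and $G^*$ arises by shortening $s$ vertex-disjoint long bands. Then\\
{\rm (i)} $\cro(G)\le\cro(G^*)+30s$, and\\
{\rm (ii)} $\cro(G^*-e)\le (1+O(1/L))\,\cro(G-e)+O(sL^2)$ for every edge $e$ of $G^*$.\\
The implied constants are absolute.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{short}.}
(i) Replace each new vertex by the disc of Observation~\ref{band}. Reordering the six edges around it takes at most $15$ crossings.

(ii) Take an optimal drawing of $G-e$ and do the following in each band. Choose $i\in[4,L-3]$ and $j\in[t-L+4,t-3]$ uniformly at random, subject to the condition that no endvertex of $e$ is within five positions of $v_i$ or $v_j$. There are at least $L-28$ choices for each. By Observation~\ref{band}, all edges incident with $v_i,\ldots,v_j$ have both endvertices in the band, and this interval contains both endvertices of $e$ or none.

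Split the interval into $I=\{v_i,\ldots,v_g\}$ and $J=\{v_{g+1},\ldots,v_j\}$ without splitting a contracted set. If $e$ lies in the interval, choose $g$ so that $e$ joins $I$ to $J$. This is possible since $e$ is an edge of $G^*$. Otherwise let $g=L+3$. In both cases $|I|,|J|\ge3$.

Erase the edges incident with $I\cup J$. Put the vertices of $G^*$ that come from $I$, and the edges among them, close to the point $v_i$. Do the same for $J$ at $v_j$. Call the four edges of fixed paths $v_iv_{i+1}v_{i+2}$ and $v_{j-2}v_{j-1}v_j$ {\em special}. The six edges leaving $I\cup J$ follow their old curves, extended along special edges. Each strand has exactly one edge between $I$ and $J$. Unless it is $e$, draw this edge along the part of its strand inside $I\cup J$, again extended along special edges.

Now each special edge is followed by at most seven curves, and every other old edge by at most one. So an old crossing gives at most $49$ new ones, and at most one if neither of its edges is special. An edge is special with probability $O(1/L)$. Hence, for some outcome, the old crossings give at most $(1+O(1/L))\cro(G-e)$ new ones.

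All other crossings are among the $O(L)$ redrawn edges of a single band. While two such edges cross twice, exchange their arcs between the two crossings, and remove self-crossings. This does not increase the number of crossings of the other kinds, and it leaves $O(L^2)$ crossings among the redrawn edges of each band. $\Box$

\medskip

Next we define the limit of a sequence $(F_n)$ of finite graphs. It is the usual ultraproduct, see for instance \cite{ES12}. Fix a nonprincipal ultrafilter on the positive integers. Limits and the phrase ``almost all $n$'' refer to it. The vertices and edges of the {\em limit} $F$ are the sequences of vertices and edges of the graphs $F_n$. Two sequences are equal, or incident, if this holds for almost all $n$.

A {\em hub} is a vertex of infinite degree in $F$. A {\em piece} is a component of the graph obtained by deleting the hubs. Pieces are countable and locally finite. The number of {\em ends} of a piece $\Gamma$ is the supremum, over finite sets $U$, of the number of infinite components of $\Gamma-U$. We call $\Gamma$ {\em tame} if one of the following holds.

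\begin{itemize}
\item[(a)] $\Gamma$ is finite and adjacent to at most one hub.
\item[(b)] $\Gamma$ is finite and adjacent to exactly two hubs, and infinitely many pieces are adjacent to both of them.
\item[(c)] $\Gamma$ has one or two ends. For every finite $U$, every infinite component of $\Gamma-U$ is adjacent to all the hubs adjacent to $\Gamma$.
\end{itemize}

\begin{lemma}\label{tame}
Suppose that $F_n$ has $m_n\to\infty$ edges and no isolated vertices, the edge multiplicities are bounded, and $\cro(F_n)=O(m_n)$. Then $F$ has a tame piece.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{tame}.}
Write $N=|V(F_n)|$. By (B), both $m_n$ and $\cro(F_n)$ are $O(N)$. A sequence of sets $Y_n\subseteq V(F_n)$ defines an {\em internal} set $Y\subseteq V(F)$. Put $\nu(Y)=\lim |Y_n|/N$. By Loeb's theorem \cite{L75}, $\nu$ extends to a countably additive probability measure, in which every set of positive measure contains an internal set of positive measure. Since $m_n=O(N)$, the hubs form a null set, and the degree is integrable on the set $V_0$ of the other vertices.

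The graph $F[V_0]$ is a countable union of limits of matchings, and each of these preserves $\nu$. So double counting remains valid in the limit: if vertices send nonnegative amounts to vertices of their own piece by a measurable rule, then the amounts sent and received have the same integral. This is the {\em mass transport principle}, see \cite{AL07}.

For a vertex $v$ of degree at most $s$, let $B_s(v)$ be the ball of radius $s$ around $v$ in the subgraph induced by the vertices of degree at most $s$. As $s$ grows, these finite balls exhaust the piece of $v$. The sets used below are defined by countably many internal conditions on such balls, so they are measurable. For fixed $s$, each ball meets a bounded number of others. Therefore, if the vertices $v$ for which $B_s(v)$ has a certain property have positive measure, then a greedy choice gives an internal set $Y$ of such vertices, with $\nu(Y)=\alpha>0$ and with pairwise disjoint balls. We call this {\em selecting} balls with the property.

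\smallskip

\noindent\underline{1.} {\em Almost every vertex lies in a piece adjacent to at most two hubs.}
We use sampling, as in \cite{C26}. If the claim fails, then for some $s$ we can select balls adjacent to three hubs. Fix $D>s$. For almost all $n$, each selected ball in $F_n$ is adjacent to three vertices of degree more than $D$. So $F_n$ contains a subdivision of a simple bipartite graph with $|Y_n|$ vertices of degree $3$ in one class and $O(N/D)$ vertices in the other.

Draw this graph optimally, and keep each vertex of the first class independently with probability $p$. A crossing survives with probability $p^2$. A simple bipartite graph has at least $|E|-2|V|$ crossings, so $p|Y_n|-O(N/D)\le O(p^2N)$. Thus $\alpha\le O(p)+O(1/(pD))$, which is false for small $p$ and large $D$.

\smallskip

\noindent\underline{2.} {\em We may assume that almost every vertex lies in an infinite piece.}
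Otherwise, either there is a piece of type (a), or we can select balls that are entire pieces adjacent to exactly two hubs. Regard each selected ball in $F_n$ as an edge between its two outside neighbors. For every fixed $D$ and almost all $n$, we get a multigraph with $|Y_n|$ edges, $O(N/D)$ vertices and crossing number $O(N)$. As $D$ is arbitrary, (B) shows that its largest multiplicity tends to infinity. This gives a piece of type (b).

\smallskip

\noindent\underline{3.} {\em Almost every vertex lies in a piece with at most two ends.}
This is the argument of Burton and Keane \cite{BK89}. If the claim fails, select balls whose deletion from their piece leaves at least three infinite components. By (C), for every $\delta>0$ there is an internal set $X$ with $\nu(X)\le\delta$ such that all components of $F-X$ are finite. Let $I$ be a component of $F[V_0\setminus X]$, and let $b(I)$ be the number of edges between $I$ and $X\cap V_0$.

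We claim that $I$ contains at most $b(I)$ selected balls. Contract these balls, take a spanning tree, and attach the $b(I)$ edges to it as separate leaves. Each ball has three infinite components next to it, and each of them contains the outer endvertex of one of the $b(I)$ edges. These three leaves are in different branches of the tree at the ball. So every ball has degree at least $3$ in the subtree spanned by the $b(I)$ leaves, and the claim follows.

Let the center of each selected ball in $I$ send $1/b(I)$ to the outer endvertex of each of the $b(I)$ edges. No vertex receives more than its degree. The centers of the selected balls that meet $X$ have measure at most $\delta$. Hence
$$\alpha-\delta\le\int_{X\cap V_0}\deg(v)\,d\nu(v).$$
The right side tends to $0$ with $\delta$, a contradiction.

\smallskip

\noindent\underline{4.} {\em Almost every vertex lies in a piece of type {\rm (c)}.}
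Let $\Gamma$ have one or two ends and at most two adjacent hubs. Call $v\in\Gamma$ {\em $s$-last} if it is adjacent to a hub $x$ which has no neighbor in some infinite component of $\Gamma-B_s(v)$. If $\Gamma$ is not tame, then it has an $s$-last vertex for some $s$.

For fixed $s$, there are only finitely many $s$-last vertices in $\Gamma$. Otherwise infinitely many of them belong to the same hub $x$. Let $v$ be one of these. Then $\Gamma-B_s(v)$ has two infinite components $A$ and $A'$, where $x$ has no neighbor in $A$ and infinitely many in $A'$. Take another such vertex $v'$, so far away that $B_s(v')\subseteq A'$. One infinite component of $\Gamma-B_s(v')$ contains $A$ and $v$. The other contains all but finitely many vertices of $A'$. Both are adjacent to $x$, a contradiction.

In each such piece that has $s$-last vertices, let every vertex distribute one unit equally among them. Each of them receives an infinite amount. By mass transport, the receivers form a null set, and then so do the senders. Taking the union over $s$ finishes the proof. $\Box$

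\medskip

Suppose that $\Gamma$ has two ends. Fix a finite set whose deletion leaves two infinite components. A {\em cut} is a set $X\subseteq V(\Gamma)$ that contains all but finitely many vertices of the first component, and only finitely many of the second. The {\em edges of the cut} are the edges of $\Gamma$ with exactly one endvertex in $X$. The {\em width} of $\Gamma$ is the least number of edges of a cut, and the cuts attaining it are {\em minimum}.

The next lemma is the redrawing step. Its choice of a radius by averaging resembles the rounding method for the $0$-extension problem in \cite{CKR05}.

\begin{lemma}\label{redraw}
Let $\Gamma$ be a tame piece in the limit of $(F_n)$, and let $e=(e_n)$ be an edge incident with $\Gamma$. Suppose that $\cro(F_n-e_n)\le K_n$ for almost all $n$, where $K_n\to\infty$. Put $\rho=\lim\cro(F_n)/K_n$. Then $\rho\le1$, unless $\Gamma$ has two ends and $e$ is an edge of a minimum cut. In that case $\rho\le w/(w-1)$, provided that the width $w$ is at least $2$.
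\end{lemma}

\noindent{\bf Proof of Lemma~\ref{redraw}.}
Fix optimal drawings of the graphs $F_n-e_n$. The {\em length} $\ell(f)$ of an edge $f=(f_n)$ of $F-e$ is the limit of the number of crossings on $f_n$ divided by $K_n$. Two edges cross at most once, so every set of edges has total length at most $1$.

Let $W\subseteq\Gamma$ be finite. Choose a vertex $\varphi(v)$ that is not a hub for each $v\in W$, and let $\varphi(v)=v$ for $v\notin W$. Let $E'$ be a finite set of edges containing $e$ and all edges incident with $W$. For each $xy\in E'$ choose a {\em route}, that is, a possibly trivial path from $\varphi(x)$ to $\varphi(y)$ in $F-e$ with no hub as an inner vertex. Then
\begin{equation}\label{move}
\rho\le 1-\ell(E'\setminus\{e\})+(\text{the sum of the lengths of the routes}).
\end{equation}
To see this, erase $E'$ from the drawing of $F_n-e_n$, put each $v\in W$ close to the old position of $\varphi(v)$, and draw the edges of $E'$ along their routes. The crossings among these edges, and the new crossings near the vertices of the routes, have bounded number. The remaining crossings are counted in (\ref{move}).

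In case (a), we can draw $\Gamma$ and its edges in a small disc at its hub, or anywhere if there is none, with $O(1)$ crossings. In case (b), some other piece adjacent to both hubs has incident edges of arbitrarily small total length. Map $\Gamma$ to one vertex of that piece and use (\ref{move}). In both cases $\rho\le1$.

Consider case (c), first with two ends. Put $w'=w-1$ if $e$ is an edge of some minimum cut, and $w'=w$ otherwise. Every cut has at least $w'$ edges other than $e$, and we may assume that $w'\ge1$. Fix a minimum cut $X$. Let $\delta>0$ and $\tau=\delta\exp(-1/\delta)$.

Choose a finite set $U\subseteq\Gamma$ that contains the endvertices in $\Gamma$ of $e$ and of the edges of the cut $X$. By enlarging $U$, we can arrange that $\Gamma-U$ consists of two infinite components $A_1\subseteq X$ and $A_2\subseteq\Gamma-X$, and that the edges incident with them have total length less than $\tau$.

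Let $h$ be the number of edges between $U$ and hubs. For $i=1,2$ there is a vertex $p_i\in A_i$ that has a route of length less than $\delta/(h+1)$ to every hub adjacent to $\Gamma$. Indeed, delete a much larger finite set and take $p_i$ in the infinite component that remains of $A_i$. By (c), this component is adjacent to all these hubs.

Let $d$ be the distance in $\Gamma-e$ with respect to $\ell$, and put $\Delta=d(p_1,p_2)$. Let $p(v)=p_1$ for $v\in X$ and $p(v)=p_2$ for the other vertices of $\Gamma$. Put $g(v)=d(v,p(v))$. Outside $U$ we have $g<\tau$. So for $\tau<r<\delta$, the set $W_r=\{v: g(v)\ge r\}$ is contained in $U$.

Let $b(r)$ count the edges of $\Gamma-e$ that have exactly one endvertex in $W_r$ and are not edges of the cut $X$. An edge $f$ is counted only for $r$ in an interval of length at most $\ell(f)$. Therefore
$$\int_\tau^\delta b(r)\,dr\le1=\int_\tau^\delta\frac{\delta}{r}\,dr,$$
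and we can fix $r$ with $rb(r)\le\delta$.

Apply (\ref{move}) with $W=W_r$ and $\varphi=p$ on $W$. Let $E'$ consist of $e$, the edges incident with $W$, and the edges of the cut $X$. For every $v\in\Gamma$ we have $d(\varphi(v),p(v))<r$. So there are routes with the following lengths.
\begin{itemize}
\item Each of the $w$ edges of the cut needs at most $\Delta+3\delta$.
\item The edge $e$, if it is not one of them, needs at most $2\delta$.
\item The $b(r)$ edges counted above need at most $\delta$ together.
\item The other edges between $W$ and hubs need at most $\delta$ together.
\item The remaining edges of $E'$ have trivial routes.
\end{itemize}

By Menger's theorem, $\Gamma-e$ has $w'$ edge-disjoint paths from $A_1$ to $A_2$. Each contains a subpath from $X\setminus W$ to $\Gamma-X-W$ whose inner vertices are in $W$. This subpath has all its edges in $E'$, and its length is at least $\Delta-2\delta$. Thus $w'(\Delta-2\delta)\le\ell(E'\setminus\{e\})\le1$. Together with (\ref{move}), this gives
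$$\rho\le 1+(w-w')\Delta+(5w+4)\delta\qquad\text{and}\qquad\Delta\le 1/w'+2\delta.$$
Letting $\delta\to0$, we obtain $\rho\le w/w'$.

If $\Gamma$ has one end, use the same construction with $X=V(\Gamma)$ and without $A_2$ and $p_2$. There are no cut edges, so $\rho\le1+4\delta$ for every $\delta>0$. $\Box$

\begin{lemma}\label{flow}
Let $\Gamma$ be a piece with two ends and width $w$. Suppose that every edge incident with $\Gamma$ is an edge of a minimum cut. Then $\Gamma$ has an acyclic orientation in which each vertex has equal indegree and outdegree, and in which there are arbitrarily large finite vertex sets entered by at most $w$ edges.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{flow}.}
For each sufficiently large finite $U$, take $w$ edge-disjoint paths from the first infinite component of $\Gamma-U$ to the second, and orient them forward. Let $U$ exhaust $\Gamma$ and use a diagonal argument. We obtain an orientation of some of the edges, balanced at each vertex, with net outflow $w$ from every cut.

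All edges of a minimum cut must point out of it. So every edge is oriented, and there is no directed cycle. Each vertex has an outgoing and an incoming edge, so it lies inside some minimum cut and outside another. Choose two such cuts for each vertex of a given finite set. Let $X_1$ be the intersection and $X_2$ the union of the chosen cuts. These are cuts that no edge enters, so exactly $w$ edges leave $X_1$. The finite set $X_2\setminus X_1$ contains the given set, and every edge entering it comes from $X_1$. $\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{upper}.}
We start with (ii). If it fails, then there are $k_n$-crossing-critical graphs $G_n$, with all degrees odd, such that $\cro(G_n)>(1+\varepsilon)k_n+n$. The bound of Richter and Thomassen gives $k_n\to\infty$. By (A), $|E(G_n)|\ge\varepsilon k_n$ and $\cro(G_n)=O(|E(G_n)|)$. By Lemma 0, the multiplicities are bounded. So Lemma~\ref{tame} gives a tame piece. By Lemma~\ref{redraw} with $K_n=k_n$, it satisfies the assumptions of Lemma~\ref{flow}. Then its vertices have even degree, a contradiction.

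\smallskip

Suppose now that (i) fails. Take $k_n$-crossing-critical graphs $G_n$ with $\cro(G_n)>(4/3+\varepsilon)k_n$ and $k_n\to\infty$. By Lemma 0, we may assume that every vertex has at least three distinct neighbors, and the multiplicities are at most $3$. Fix $L$ so that the factor in Lemma~\ref{short}~(ii) is at most $1+\varepsilon/4$.

In each $G_n$, choose a family of disjoint long bands such that the graph $G_n^*$ obtained by shortening them has as few vertices as possible. Put $m_n=|E(G_n^*)|$. The family has at most $m_n$ members, so Lemma~\ref{short} and (A) give
$$(4/3+\varepsilon)k_n-30m_n\le\cro(G_n^*)\le(1+\varepsilon/4)k_n+O(m_n).$$
Hence $k_n=O(m_n)$ and $\cro(G_n^*)=O(m_n)$. The multiplicities in $G_n^*$ are at most $6$. By Lemma~\ref{tame}, the limit of $(G_n^*)$ has a tame piece $\Gamma$.

To make the additive errors in Lemma~\ref{short} negligible, we now undo most of the shortenings. Consider $\Gamma$ and, in case (b), a countably infinite set of pieces adjacent to its two hubs. These pieces meet countably many shortened bands. Represent them by sequences $(B_n^1),(B_n^2),\ldots$ Let $F_n$ be obtained from $G_n$ by shortening only the bands $B_n^i$ with $i\le\sqrt{k_n}$. The limit of $(F_n)$ contains the same pieces that we considered, with the same edges to the same hubs. So $\Gamma$ is tame there as well.

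Put $K_n=(1+\varepsilon/2)k_n$. By Lemma~\ref{short}, for large $n$ every edge $e_n$ of $F_n$ satisfies $\cro(F_n-e_n)\le K_n$, while
$$\lim\frac{\cro(F_n)}{K_n}\ge\frac{4/3+\varepsilon}{1+\varepsilon/2}>\frac43.$$
By Lemma~\ref{redraw}, $\Gamma$ satisfies the assumptions of Lemma~\ref{flow}, with $w\le3$. Take the orientation given there, and a finite set $S$ entered by at most three edges, with $|S|>(12L+13)(2L+6)$. List $S$ in a topological order. The edges incident with $S$ split into at most three directed paths that start and end outside $S$. So $S$ is a band of $G_n^*$ for almost all $n$. Fix such an $n$.

At most six edges join $S$ to its complement, so at most six shortened bands meet both. Remove their vertices from $S$, and let $Z$ be the rest. We removed at most $12L+12$ vertices. Hence $Z$ is a union of at most $12L+13$ intervals of $S$, and $|Z|>(12L+13)(2L+5)$.

Each of these intervals becomes a band of $G_n$ when the contractions are undone. Indeed, a contracted vertex has three incoming and three outgoing edges. The three parallel edges to its partner have the same direction, by acyclicity. So we can replace the vertex by its original vertices, in the original or the reverse order, and continue the strands through them.

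In the chosen family, replace the bands lying in $Z$ by those of the new bands that are long. After shortening, each interval of $Z$ contributes at most $2L+5$ vertices. The resulting graph is smaller than $G_n^*$, a contradiction. $\Box$

\section{Proof of Theorem~\ref{lower}}

The previous proof suggests looking at graphs in which every edge lies in a minimum cut of a long chain. Like many constructions of crossing-critical graphs \cite{PR03}, ours is a ring of identical tiles. Each tile is an acyclic flow of value $\Lambda$, and it has one light edge that must get from one side of the ring to the other. This costs $\Lambda$ crossings. After the deletion of any edge, the ring has a bottleneck of $\Lambda-1$ edges, and all light edges can cross there. So we save one crossing per tile.

The difficulty is that the light edge itself lies in a cut with only $\Lambda-1$ other edges, and it could try to cross just those. To prevent this, we force two stars of the tile to cross, so that no curve in the drawing follows such a cut.

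\medskip

Let $M=800$, $\Lambda=400M=M^2/2$ and $q=90M^2+\Lambda=57\,920\,000$. An edge of {\em weight} $p$ stands for $p$ parallel edges. The tile $T$ has vertices
\begin{equation}\label{order}
a,\ l_1,\ r_1,\ x,\ l_2,\ r_2,\ l_3,\ r_3,\ u,\ v,\ l_4,\ r_4,\ y,\ l_5,\ r_5,\ b.
\end{equation}
Its {\em frame} is the cycle formed by two paths, with the following weights in order.
$$\begin{array}{l|llllll}
al_1l_2l_3l_4l_5b\ &\ 197M,&\ 190M,&\ 190M-1,&\ 191M-1,&\ 191M-1,&\ 195M-1\\
ar_1r_2r_3r_4r_5b\ &\ 197M,&\ 190M,&\ 190M,&\ 191M,&\ 191M+1,&\ 195M+1
\end{array}$$
The other edges and their weights are as follows. See {\bf Fig.~\ref{tile}}.
$$\begin{array}{l|l@{\qquad}l|l@{\qquad}l|l}
l_1x,\ r_1x&\ 7M&yl_5,\ yr_5\ &\ 4M&l_2u,\ vr_4\ &\ M+1\\
xl_2,\ xl_3,\ xr_2,\ xr_3\ &\ M&l_4y,\ r_4y&\ M&ul_4,\ r_2v&\ M\\
xb&\ 10M&ay&\ 6M&uv&\ 1
\end{array}$$
The edge $uv$ is {\em light}, and all other edges are {\em heavy}. Orient every edge forward in the order (\ref{order}). A check at each vertex shows that the weights form a flow of value $\Lambda$ from $a$ to $b$.

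For $n\ge3$, let $G_n$ consist of copies $T_1,\ldots,T_n$ of $T$, where the vertex $b$ of $T_i$ is identified with the vertex $a$ of $T_{i+1}$, cyclically.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9,
 p/.style={circle,draw,fill=white,inner sep=0pt,minimum size=13pt,font=\scriptsize}]
\node[p] (a) at (-4,0) {$a$}; \node[p] (b) at (4,0) {$b$};
\node[p] (x) at (2.4,0) {$x$}; \node[p] (y) at (-2.4,0) {$y$};
\node[p] (u) at (0,2.5) {$u$}; \node[p] (v) at (0,-2.5) {$v$};
\foreach \n/\s/\h in {1/-2.8/1.1,2/-1.4/1.5,3/0/1.6,4/1.4/1.5,5/2.8/1.1}{
 \node[p] (l\n) at (\s,\h) {$l_\n$}; \node[p] (r\n) at (\s,-\h) {$r_\n$};}
\draw[very thick] (a)--(l1)--(l2)--(l3)--(l4)--(l5)--(b)
 (a)--(r1)--(r2)--(r3)--(r4)--(r5)--(b);
\foreach \z in {l1,l2,l3,r1,r2,r3,b} \draw (x)--(\z);
\foreach \z in {l4,l5,r4,r5,a} \draw (y)--(\z);
\draw (l2)--(u)--(l4) (r2)--(v)--(r4);
\draw[dashed,rounded corners=20pt] (u)--(-4.9,2.5)--(-4.9,-2.5)--(v);
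\end{tikzpicture}
\caption{The tile $T$. The frame is bold and the light edge is dashed.}\label{tile}
\end{figure}

\begin{lemma}\label{after}
There is a constant $c_0$ such that $\cro(G_n-e)\le(q-1)n+c_0$ for every $n$ and every single edge $e$ of the multigraph $G_n$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{after}.}
By symmetry, let $e$ belong to $T_1$. Draw the heavy edges of $T_2,\ldots,T_n$ in a row, as in Fig.~\ref{tile}. Each tile has $2\cdot9M\cdot5M=90M^2$ crossings. Draw their $n-1$ light edges as nested arcs around the left end of the row.

Choose an initial segment $S$ of (\ref{order}) that contains exactly one endvertex of $e$. In $T_1-e$, exactly $\Lambda-1$ edges leave $S$. Put the vertices of $S$ close to the right end of the row, which is the vertex $a$ of $T_1$. Put the other vertices of $T_1$ close to the left end. Lead the $\Lambda-1$ edges between them in a bundle that crosses each of the nested arcs once. The edges of $T_1$ cross each other $O(1)$ times. The total is $(n-1)(90M^2+\Lambda-1)+O(1)$. $\Box$

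\begin{observation}\label{stars}
Let $z_1,\ldots,z_6$ lie in this order on the boundary of a disc. Join an inner point $x$ to $z_1,z_3,z_5$ and another inner point $y$ to $z_2,z_4,z_6$ by edges in the disc. Then the two stars cross each other at least twice.
\end{observation}

Indeed, the path $z_1xz_3$ crosses both $z_2yz_4$ and $z_2yz_6$. So a single crossing would lie on $yz_2$. By symmetry it would also lie on $yz_4$, which is impossible.

\begin{lemma}\label{before}
For every $n\ge3$, we have $\cro(G_n)\ge qn$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{before}.}
Take an optimal drawing of $G_n$ on the sphere, and keep one random edge from each parallel class. Let the weight of a remaining crossing be the product of the weights of its two edges. The expected total weight is at most $\cro(G_n)$. Fix an outcome with at most this weight. We distribute the weight so that every tile receives at least $q$.

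First consider the crossings of two heavy edges. If both are in the same tile, it gets the whole weight. Otherwise their tiles get half each. A tile is {\em rich} if it has now received at least $q=90M^2+M^2/2$, and {\em poor} otherwise. Let $T$ be a poor tile.

\smallskip

\noindent\underline{1.} {\em The frame.}
A crossing of a frame edge with a heavy edge has weight at least $189M^2>2q$. So neither edge of such a crossing belongs to $T$. In particular, the frame of $T$ is a simple closed curve. The frames of the other tiles contain an arc from $b$ to $a$ that meets the heavy edges of $T$ only at its ends. Call the side of the frame that contains this arc the {\em outside}. In the outside, the arc separates the vertices $l_i$ from the vertices $r_i$. Hence $x$, $y$ and their edges are inside.

\smallskip

\noindent\underline{2.} {\em The two stars.}
Divide the edges at $x$ into three groups, going to $\{l_1,l_2,l_3\}$, $\{r_1,r_2,r_3\}$ and $b$. Their total weights are $9M$, $9M$ and $10M$. Divide the edges at $y$ into those going to $\{l_4,l_5\}$, $\{r_4,r_5\}$ and $a$, with total weights $5M$, $5M$ and $6M$. The six groups alternate along the frame.

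Choose one edge from each group independently, with probability proportional to its weight. By Observation~\ref{stars}, the chosen stars cross at least twice. Taking expectations, we get
$$\sum\frac{ww'}{WW'}\ge2.$$
The sum is over the crossings of an edge at $x$ with an edge at $y$. Here $w,w'$ are the weights of these edges, and $W,W'$ are the weights of their groups.

We have $WW'\ge45M^2$, with strict inequality if $xb$ or $ay$ is involved. So $\sum ww'\ge90M^2$. This sum is a multiple of $M^2$ and $T$ is poor, so equality holds, and none of these crossings is on $xb$ or $ay$. Moreover, the heavy edges of $T$ have no further crossing with heavy edges, since that would give $T$ at least $M^2/2$ more.

There are two consequences. First, the stars $\{l_1x,r_1x,xb\}$ and $\{ay,yl_5,yr_5\}$ cross, so one of $l_1x,r_1x$ crosses one of $yl_5,yr_5$ at a point $z$. Second, $u$ and $v$ are outside, as otherwise $l_2ul_4$ would cross $l_3xb$, or $r_2vr_4$ would cross $r_3xb$.

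\smallskip

\noindent\underline{3.} {\em Rerouting the flow.}
Regard $z$ as a vertex. This creates the directed cycles
$$zxl_2ul_4yz,\qquad zxr_2vr_4yz,\qquad zxl_2uvr_4yz.$$
Subtract $M$, $M$ and $1$ units of flow along them, respectively. The flow becomes $0$ on all edges at $u$ and $v$, and on $xr_2$ and $l_4y$. It becomes $-1$ on $xl_2$ and $r_4y$, $5M-1$ on $zx$, and $2M-1$ on $yz$. Its value is still $\Lambda$, and its absolute value nowhere exceeds the weight.

Decomposing this flow, we obtain $\Lambda$ curves $Q_1,\ldots,Q_\Lambda$ from $a$ to $b$. They run along heavy edges of $T$ and avoid the outside. Each segment of an edge is used by at most as many curves as its weight.

\smallskip

\noindent\underline{4.} {\em The light edge.}
We now give each poor tile $T$ two more kinds of crossings:
\begin{itemize}
\item those of its light edge with heavy edges, or with light edges of rich tiles;
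\item those of its heavy edges with light edges of rich tiles.
\end{itemize}
No crossing is given twice. It remains to show that these have weight at least $\Lambda$.

In every other poor tile, take the $\Lambda$ curves of Step 3. In every rich tile, decompose the original flow into $\Lambda$ paths, only one of which uses the light edge. Concatenate all these into curves $P_1,\ldots,P_\Lambda$ from the vertex $b$ of $T$ around the ring to its vertex $a$, so that only $P_\Lambda$ may use light edges.

Suppose that $P_i$ meets the heavy edges of $T$ only at $a$ and $b$. Then it runs outside, since it avoids $l_1xr_1$. Take simple arcs $P\subseteq P_i$ and $Q\subseteq Q_i$ between $a$ and $b$. The arc $P$ cuts the outside into two regions. The edges $l_2u$ and $r_2v$ show that $u$ is in one of them and $v$ is in the other. These regions lie on different sides of the Jordan curve $P\cup Q$. Therefore the edge $uv$ crosses $P_i\cup Q_i$.

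By Step 2, this applies to every $i<\Lambda$. It also applies to $i=\Lambda$, unless the light edge of a rich tile crosses a heavy edge of $T$. In that event $T$ gets this crossing instead. A crossing of $uv$ with an edge of weight $p$ has weight $p$, and it serves at most $p$ indices $i$. So $T$ receives at least $\Lambda$ in this step, and at least $90M^2+\Lambda=q$ in total. $\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{lower}.}
Let $n$ be the largest integer with $(q-1)n+c_0<k$. By Lemma~\ref{after}, $\cro(G_n-e)<k$ for every edge $e$. By Lemma~\ref{before}, for large $k$,
$$\cro(G_n)\ge qn\ge\frac{q}{q-1}\,k-O(1)\ge(1+10^{-8})k.$$
So $G_n$ is $k$-crossing-critical. Subdividing each edge makes it simple, and changes neither its crossing number nor its criticality. $\Box$

\section*{Notations}

$L$: a shortened band keeps $L$ original vertices on each side.

$G^*$: the graph obtained from $G$ by shortening bands.

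$F$, $\nu$: the limit of a sequence of graphs, and the measure on its vertices.

$\Gamma$: a piece, that is, a component of $F$ after the hubs are deleted.

$B_s(v)$: the ball of radius $s$ around $v$, among the vertices of degree at most $s$.

$w$: in Section 3, the width of a piece with two ends.

$\ell(f)$: the limit of the normalized number of crossings on the edge $f$.

$M=800$: the unit of weight of the heavy edges of the tile $T$.

$\Lambda=400M$: the value of the flow through $T$.

$q=90M^2+\Lambda$: the lower bound on the number of crossings per tile.

\end{document}
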